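\documentclass[10pt]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\QD}{QD}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{cora}{Corollary A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title[Unboundedly many minimal surfaces]{Unboundedly many stable minimal surfaces for Hitchin representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for fixed large $n$ and $g$, the number of stable equivariant minimal surfaces is unbounded on the $\mathrm{PSL}(n,\R)$ Hitchin component in genus $g$, and that these surfaces can be arbitrarily far apart in Teichm\"uller space. Thus Labourie's uniqueness conjecture fails even up to bounded ambiguity. The number of minimal surfaces is already unbounded for products of three closed hyperbolic surfaces of a fixed genus. Both results come from minimal maps to products of $\R$-trees whose energy functional is invariant under a Dehn twist.
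\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus $g\geq 2$ with Teichm\"uller space $\mathbf T_g$, and let $\rho$ be an isometric action of $\pi_1(\Sigma_g)$ on a non-positively curved space $X$. The energy functional of $\rho$ is
$$\mathbf E_\rho(S)=\inf_f\mathcal E(S,f),\qquad S\in\mathbf T_g,$$
where $f:\tilde S\to X$ runs over the $\rho$-equivariant maps and $\mathcal E$ is the Dirichlet energy on a fundamental domain. For the actions considered here, the infimum is attained by a unique harmonic map, and $S$ is a critical point of $\mathbf E_\rho$ exactly when that map is minimal. We then call $S$ a \emph{minimal surface for $\rho$}. It is \emph{non-degenerate} if the Hessian of $\mathbf E_\rho$ at $S$ is non-degenerate, and \emph{strictly stable} if the Hessian is positive definite.

Labourie proved that every Hitchin representation has a minimal surface, and conjectured that it has only one \cite{L1}. This would attach a canonical Riemann surface to each Hitchin representation. Uniqueness holds in rank $2$ \cite{Sc,Lo,L2}. Markovi\'c used his new main inequality to reprove uniqueness for products of two hyperbolic surfaces \cite{M1} and to disprove it for products of three \cite{M2}. Markovi\'c, Sagman and Smillie explained the failure through minimal maps to products of $\R$-trees \cite{MSS}, and Markovi\'c and Sagman showed that the new main inequality characterizes the minimizers among these maps \cite{MS}. Sagman and Smillie disproved the conjecture for all split groups of rank at least $3$, when $g\geq3$ \cite{SS}; see \cite{DDKP} for the persistence of their examples.

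These arguments produce an unstable minimal surface, which cannot be the minimizer. They leave open whether the conjecture is true up to a bounded error: the number of minimal surfaces, or the diameter of the set they form in $\mathbf T_g$, might be bounded in terms of the genus and the group. We show that there is no bound of either kind, even for strictly stable surfaces.

\subsection{Hitchin representations}
We give $\mathbf T_g$ the Teichm\"uller metric.

\begin{thma}
There are integers $n_0$ and $g_0$ with the following property. For every $n\geq n_0$ and $g\geq g_0$ there exist $S\in\mathbf T_g$, a Dehn twist $\tau$ about a non-separating curve, $\eta>0$, and Hitchin representations $\rho_t:\pi_1(\Sigma_g)\to\mathrm{PSL}(n,\R)$, such that for all large $t$ and every integer $m$ with $|m|\leq e^{\eta t}$, the representation $\rho_t$ has a strictly stable minimal surface within distance $e^{-\eta t}$ of $\tau^{2m}S$.
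\end{thma}

These surfaces have area $O(t^2)$, so their number is at least exponential in the square root of the area.

\begin{cora}
Let $g\geq g_0$. For all but finitely many split real simple adjoint groups $G$, and for every $N$, some Hitchin representation $\pi_1(\Sigma_g)\to G$ has $N$ strictly stable minimal surfaces at pairwise distance at least $N$.
\end{cora}

For products of hyperbolic surfaces we reach the smallest possible rank.

\begin{thmb}
Let $g\geq g_0$ and $n\geq 3$. The conclusion of Theorem A holds for products of Fuchsian representations $\rho_t:\pi_1(\Sigma_g)\to\mathrm{PSL}(2,\R)^n$, with ``non-degenerate'' in place of ``strictly stable''. For $n\geq n_0$ it holds with ``strictly stable''.
\end{thmb}

So the diagonal homotopy class in a product of two closed hyperbolic surfaces of genus $g$ contains one minimal surface, and with three factors it can contain arbitrarily many. Through a maximal polydisk, Theorem B also applies to maximal representations into any simple adjoint group of Hermitian type and rank at least $3$. In rank $2$, maximal representations have a unique minimal surface \cite{CTT}.

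\begin{remark}
Quasi-Fuchsian manifolds with many minimal surfaces were constructed by Huang and Wang, using barriers \cite{HW}. The mechanism here is different.
\end{remark}

\begin{remark}
We make no attempt to estimate $n_0$ and $g_0$. The proof of Theorem A really uses large rank, and it does not decide what happens for $\mathrm{PSL}(4,\R)$. We also do not decide whether a single Hitchin representation can have infinitely many minimal surfaces.
\end{remark}

\subsection{Minimal maps to products of $\R$-trees}
Let $\QD(S)$ be the space of holomorphic quadratic differentials on $S$. Non-zero $\phi_1,\dots,\phi_k\in\QD(S)$ with $\sum\phi_j=0$ determine an equivariant minimal map from $\tilde S$ to the product of the $\R$-trees dual to their vertical foliations. Non-degeneracy and strict stability of such a tuple are defined in Section \ref{s:second}.

\begin{thmc}
For every sufficiently large $g$ there are $S\in\mathbf T_g$, a non-separating simple closed curve $\gamma$, and a non-degenerate triple $\phi_1,\phi_2,\phi_3\in\QD(S)$ summing to zero, such that each $\phi_j$ has simple zeros and a closed vertical leaf homotopic to $\gamma$. For some $k$ independent of $g$, the same is true with a strictly stable $k$-tuple in place of the triple.
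\end{thmc}

The Dehn twist $\tau$ about $\gamma$ fixes each of these measured foliations, so the energy functional of the product of trees is $\tau$-invariant. Hence this action has infinitely many minimal surfaces, namely the points $\tau^mS$. Theorems A and B say that many of them survive when the trees are replaced by a symmetric space.

Theorem C is proved in Section \ref{s:trees}. We first work on an annulus. If a round circle is a vertical leaf of $p(z)dz^2/z^2$, then $p$ has positive mean, so differentials of this kind cannot sum to zero. The starting observation is that the mean can be negative when the leaf doubles back. We obtain stability from the functional $\mathcal F$ of \cite[Section 5]{M2} and \cite[Theorem C]{MS}, which was introduced to detect instability. We then close up the annulus, multiplying all the differentials by a common function whose zeros impose Dirichlet conditions on the Jacobi operator.

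In Section \ref{s:high} we pass to Higgs bundles with eigenvalues $\pm tc\sqrt{\phi_j}$. As in \cite{SS}, the analysis rests on estimates of Simpson and Mochizuki. The new difficulty is that a Hitchin representation is irreducible, while the leaves of the different $\phi_j$ are different curves. We put the $\phi_j$ at widely separated scales, compensate with large multiplicities, and twist one scale at a time. The result is that $\rho_t\circ\tau^{2m}$ is the holonomy of an exponentially small perturbation of the flat connection of $\rho_t$.

\section{Preliminaries}

\subsection{Closed leaves}
A vertical leaf of a holomorphic quadratic differential $\phi$ is a curve that avoids the zeros and along which $\re\sqrt\phi=0$. On a closed surface, the projection from $\tilde S$ to the tree dual to the vertical foliation is harmonic, with Hopf differential $\phi/4$; see \cite{W} and \cite[Section 3.1]{MS}. A \emph{core leaf} in an annulus is a closed vertical leaf that is essential in the annulus. Near a closed leaf, $\sqrt\phi$ is single valued and has non-zero imaginary period.

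\begin{lem}\label{leaf}
Let $\alpha$ be a holomorphic $1$-form with imaginary period on a compact annulus, and let $h=\re\int\alpha$. If the minimum of $h$ on one boundary component exceeds its maximum on the other, then $\alpha^2$ has a core leaf. In particular, a closed leaf persists under small perturbations of the differential that keep the period imaginary.
\end{lem}
\begin{proof}
A regular level set at an intermediate height is a compact $1$-manifold separating the boundary components, so it has an essential component. For the last statement, apply this to a thin band around the leaf.
\end{proof}

A closed leaf lies in a band of closed leaves. Sliding along them gives a Dehn twist that is supported in the band and preserves each of its leaves. We call it a \emph{leafwise twist}. Its $m$-th power has derivative $O(1+|m|)$.

\subsection{The second variation}\label{s:second}
Let $\phi=(\phi_1,\dots,\phi_k)$ be non-zero holomorphic quadratic differentials on a Riemann surface $S$, summing to zero, and let $S^*$ be the complement of their zeros. Let $\mathcal L_j\to S^*$ be the flat real line bundle with the monodromy of $\alpha_j=\sqrt{\phi_j}$, and let $\mathcal L=\bigoplus\mathcal L_j$. Then $\alpha=(\alpha_1,\dots,\alpha_k)$ is a holomorphic $1$-form with values in $\mathcal L\otimes\C$, and $\alpha\cdot\alpha=0$ for the complex bilinear dot product. In local formulas we identify tensors with their coefficients and omit $dx\,dy$.

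Let $\Omega\subset S$ be relatively compact with smooth, possibly empty, boundary contained in $S^*$. Let $H^1_0(\Omega)$ be the $W^{1,2}$ closure of the smooth sections of $\mathcal L$ with compact support in $\Omega\cap S^*$. By truncation and logarithmic cut-off, it consists of all $W^{1,2}$ sections with zero trace on $\partial\Omega$, and removing finitely many more points does not change it. For $v\in H_0^1(\Omega)$ we have $|d|v||\leq|dv|$, so $|v|\in L^q$ for all $q<\infty$.

For such $v$, and a Beltrami form $\mu$ with $\mu\alpha\in L^2$, put
$$\mathcal Q(\mu,v)=\int_\Omega|v_{\bar z}-2\mu\alpha|^2-2|\mu\alpha|^2,\qquad
Q(v)=\int_\Omega|v_z|^2-2\frac{|\alpha\cdot v_z|^2}{|\alpha|^2}.$$
Up to a constant, $\mathcal Q$ is the second variation of energy when both the complex structure and the map move, and $Q$ is the second variation of area (compare \cite{EM}). We use the same letters for the associated bilinear forms. Completing the square gives
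\begin{equation}\label{square}
\mathcal Q(\mu,v)=Q(v)+2\int_\Omega|\alpha|^2|\mu-\mu_v|^2,\qquad \mu_v=\overline{\alpha\cdot v_z}/|\alpha|^2.
\end{equation}

A section $v$ is \emph{normal} if $\alpha\cdot v=0$. In general $v=v^\perp+2\re(\varphi\alpha)$, where $v^\perp$ is normal and $\varphi=\bar\alpha\cdot v/|\alpha|^2$. The density $\omega=|\alpha\wedge\alpha'|^2/|\alpha|^4$ depends only on the ratios of the $\phi_j$. Dividing out common zeros, we see that $\omega=O(1/|z|)$ in a coordinate centred at a point of $S\setminus S^*$. The derivative of the normal projection is $O(\sqrt\omega)$, so $v\mapsto v^\perp$ is bounded on $H^1_0$. For normal $v$ we have $\alpha\cdot v_z=-\alpha'\cdot v$, and so
\begin{equation}\label{potential}
Q(v)=\int_\Omega\frac14|dv|^2-2\frac{|\alpha'\cdot v|^2}{|\alpha|^2},\qquad \frac{|\alpha'\cdot v|^2}{|\alpha|^2}\leq\omega|v|^2 .
\end{equation}
The second term of $Q$ is therefore a compact quadratic form on normal sections.

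If $\varphi$ is a smooth vector field with compact support in $\Omega$ and $w=2\re(\varphi\alpha)$, then $\mu_w=\varphi_{\bar z}$. Integration by parts gives $\re\int v_z\cdot w_{\bar z}=2\re\int\varphi_{\bar z}\,\alpha\cdot v_z$ for all $v\in H_0^1$. These two identities say that
\begin{equation}\label{radical}
\mathcal Q\big((\varphi_{\bar z},w),(\mu,v)\big)=0\quad\text{for all }(\mu,v).
\end{equation}
By \eqref{square} and density, $Q(v,v')=Q(v^\perp,v'^\perp)$ for all $v,v'\in H^1_0$.

\begin{defn}
A Jacobi field is a normal $v\in H^1_0(\Omega)$ with $Q(v,\cdot)=0$. We say that $\phi$ is \emph{non-degenerate} on $\Omega$ if there is no non-zero Jacobi field, and \emph{strictly stable} on $\Omega$ if $Q(v)>0$ for every non-zero normal $v\in H^1_0(\Omega)$.
\end{defn}

When $S\in\mathbf T_g$ we take $\Omega=S$, and we fix a vector space $\mathcal B$ of smooth Beltrami forms that maps isomorphically onto $T_S\mathbf T_g$.

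\begin{lem}\label{joint}
Let $S\in\mathbf T_g$ and suppose that the $\phi_j$ have simple zeros. If $\phi$ is non-degenerate, then $\mathcal Q$ has trivial radical on $\mathcal B\times H^1_0(S)$. If $\phi$ is strictly stable, then $\mathcal Q$ is positive definite there.
\end{lem}
\begin{proof}
Every smooth Beltrami form is the sum of an element of $\mathcal B$ and some $\varphi_{\bar z}$. By \eqref{radical}, an element $(\mu,v)$ of the radical pairs trivially with $(\mu',0)$ for every smooth $\mu'$. Hence $\mu=\mu_v$ and $v^\perp$ is a Jacobi field, so $v^\perp=0$. In the strictly stable case, \eqref{square} gives the same conclusions whenever $\mathcal Q(\mu,v)\leq0$.

Thus $v=2\re(\varphi\alpha)$ with $\varphi_{\bar z}=\mu$ on $S^*$. Near a puncture, $\varphi$ is a smooth function plus a holomorphic function on the punctured disk. Since $|\alpha|\geq c|z|^{1/2}$, we have $|z|^{1/2}\varphi\in L^4$, and the singularity is removable. So $\mu$ is infinitesimally trivial, which forces $\mu=0$, and then $\varphi=0$.
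\end{proof}

\subsection{Harmonic bundles}\label{s:bundles}
Let $n=2M$ and $G=\mathrm{Sp}(2M,\R)$, or $n=2M+1$ and $G=\mathrm{SO}(M,M+1)$. An equivariant harmonic map from $\tilde S$ to the symmetric space of $G$ is described by the following data:
\begin{itemize}
\item a real Euclidean bundle $E\to S$ of rank $n$ with a metric connection $D$;
\item a parallel orthogonal automorphism $J$ with $J^2=(-1)^{n+1}$;
\item a $1$-form $\Psi$ with values in the bundle $\mathfrak p$ of symmetric endomorphisms anticommuting with $J$, such that $D+\Psi$ is flat and $\Psi^{1,0}$ is holomorphic.
\end{itemize}
The connection $D+\Psi$ preserves the bilinear form $\langle J\cdot,\cdot\rangle$. We call connections and automorphisms that preserve this form \emph{compatible}.

Fix distinct non-zero $\psi_1,\dots,\psi_M\in\QD(S)$. By Hitchin's theorem \cite{Hi}, for each $t\geq1$ there are such data with Hitchin holonomy for which $\Psi=t(\Phi+\Phi^*)$, with $\Phi$ of type $(1,0)$ and
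\begin{equation}\label{char}
\det(\lambda-\Phi)=\lambda^{n-2M}\prod_{a=1}^M(\lambda^2-\psi_a).
\end{equation}
We call this family the \emph{Hitchin ray}. The direct sum of the rank $2$ Hitchin rays of the individual $\psi_a$ also satisfies \eqref{char}, with $n=2M$. We call it the \emph{product ray}; its holonomy is a product of Fuchsian representations. For either ray, we write $\nabla_t=D+\Psi$ and denote the holonomy by $\rho_t$, and we suppress $t$ from the rest of the notation. The centralizer of $\rho_t$ is compact, so on every Riemann surface the $\rho_t$-equivariant harmonic map is unique and has invertible Jacobi operator. The surface $S$ is minimal for $\rho_t$ when $\sum\psi_a=0$.

Let $S^\circ$ be the complement of the finite set where two eigenvalues of $\Phi$ coincide. We use the following estimates, which go back to Simpson \cite{Si}.

\begin{thm}[Section 2 of \cite{Mo}]\label{mochizuki}
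Along a ray, $|\Phi|$ is bounded on $S$ independently of $t$. On each compact subset of $S^\circ$, every eigenprojection $\pi$ of $\Phi$ satisfies $|\pi-\pi^*|=O(e^{-ct})$ for some $c>0$.
\end{thm}

By the first statement and elliptic regularity, if a disk of radius $1/t$ is rescaled to unit size, then $\Psi$ and the curvature of $D$ are bounded there with all derivatives, uniformly in $t$. Hence the usual local elliptic estimates for $D$ hold at scale $1/t$ with uniform constants.

\section{Minimal maps into products of $\R$-trees}\label{s:trees}

In this section $\zeta=\log z=x+i\theta$ is the flat coordinate on $\C^*$, and $A_R=\{1/R<|z|<R\}$. For $u$ holomorphic near a simple closed curve going once around $0$, we write $\langle u\rangle=\frac1{2\pi i}\oint u\,d\zeta$. For a Laurent polynomial this is the constant coefficient.

\subsection{Minimal annuli}
We start by reversing the sign of the mean. The use of Runge's theorem to design Weierstrass data goes back to Jorge and Xavier \cite{JX}.

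\begin{lem}\label{hook}
There are $R>1$ and a Laurent polynomial $u$ with no zeros on $\overline{A_R}$, such that $\langle u\rangle=1$, the number $\langle u^2\rangle$ is real and negative, and $u^2d\zeta^2$ has a core leaf in $A_R$.
\end{lem}
\begin{proof}
Choose a real analytic embedded closed curve in the cylinder $\C/2\pi i\Z$, regularly parametrized with $\sigma(s+2\pi)=\sigma(s)+2\pi i$, that doubles back: $\sigma'(0)$ is a negative multiple of $i$, and the curvature at $s=0$ is not zero. For real $a$ and $K$, define a holomorphic function $u_a$ near $\sigma$ by
$$u_a(\sigma(s))\,\sigma'(s)=i\,e^{K\cos(s-a)}.$$
Then $\sigma$ is a vertical leaf of $u_a^2d\zeta^2$, $\langle u_a\rangle>0$, and
$$\langle u_a^2\rangle=\frac1{2\pi}\int_0^{2\pi}e^{2K\cos(s-a)}\frac{i}{\sigma'(s)}\,ds .$$
As $K\to\infty$, the argument of this number tends to that of $i/\sigma'(a)$, uniformly in $a$. So we can fix a small $a_0>0$, and then a large $K$, such that $a\mapsto\langle u_a^2\rangle/\langle u_a\rangle^2$, $|a|\leq a_0$, is a path in the open left half-plane with endpoints on opposite sides of the real axis.

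An embedded essential curve in a flat cylinder has turning number zero. Hence $u_a=\exp(\chi_0+\chi_1\cos a+\chi_2\sin a)$, where the $\chi_i$ are holomorphic near a compact annulus around $\sigma$. Choose $R$ so that this annulus lies in $A_R$. Approximate the $\chi_i$ on it by Laurent polynomials, using Runge's theorem, and then replace $\exp$ by a Taylor polynomial of high degree. We get a continuous family of Laurent polynomials $\tilde u_a$, without zeros on $\overline{A_R}$ and as close to $u_a$ as we like near $\sigma$. By the intermediate value theorem, $u=\tilde u_a/\langle\tilde u_a\rangle$ has $\langle u^2\rangle<0$ for some $a$. Lemma \ref{leaf} provides the leaf.
\end{proof}

\begin{defn}
A \emph{model} on $A_R$ is a tuple $p=(p_1,\dots,p_k)$, $k\geq3$, of non-zero Laurent polynomials summing to zero, such that each $p_jd\zeta^2$ has a core leaf $\sigma_j\subset A_R$, and such that the linear functionals
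$$\Lambda_j(\chi)=\oint_{\sigma_j}\chi\,p_j^{-1/2}\,d\zeta$$
on Laurent polynomials are not all proportional over $\C$.
\end{defn}

Each $\Lambda_j$ is non-zero, since $\Lambda_j(p_j)\neq0$. The last condition will let us correct periods.

\begin{prop}\label{three}
There is a model with $k=3$.
\end{prop}
\begin{proof}
With $u$ from Lemma \ref{hook}, write $p_3=u^2=-2\beta+\sum_{l\neq0}c_lz^l$, where $\beta>0$. We look for $p_1=\beta+\sum_{l\neq0}a_lz^l$ real on $|z|=r$, and $p_2=\beta+\sum_{l\neq0}b_lz^l$ real on $|z|=1/r$. This means that $a_l=r^{-2l}\overline{a_{-l}}$ and $b_{-l}=r^{-2l}\overline{b_l}$ for $l>0$. The condition $p_1+p_2+p_3=0$ becomes
$$b_l+r^{-2l}\overline{a_{-l}}=-c_l,\qquad a_{-l}+r^{-2l}\overline{b_l}=-c_{-l},\qquad l>0.$$
These equations have a unique solution, and it stays bounded as $r\to\infty$. Hence $p_1=\beta+O(1/r)$ on $|z|=r$, and $p_2=\beta+O(1/r)$ on $|z|=1/r$. For large $r$ both are positive, so the two circles are vertical leaves. Take $R>r$ large enough that $A_R$ also contains the leaf of $p_3d\zeta^2$.

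Suppose that $\Lambda_1=c\Lambda_2$. Then $p_1^{-1/2}$ near the outer circle and $cp_2^{-1/2}$ near the inner circle have the same Laurent series. The series converges between the circles, so $p_1$ and $p_2$ are proportional. Then $p_1$ is real on one circle and has constant argument on the other, with mean $\beta$ on both, so it is real on both and hence constant. This gives $u^2=-2\beta$, contradicting $\langle u\rangle=1$.
\end{proof}

\subsection{A stable minimal annulus}
The squares of suitable rotations of $u$ add up to a negative constant. We could cancel this constant with one more function, itself constant. Instead we use a family of rapidly oscillating functions with the same sum of squares, which makes a large positive contribution to the second variation.

\begin{prop}\label{stable}
There is a model on some $A_R$ that has no zeros on $\overline{A_R}$ and is strictly stable on $A_R$.
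\end{prop}
\begin{proof}
Let $u$ and $A=A_R$ be as in Lemma \ref{hook}. We take $p_j=u_j^2$, where the $u_j$ come in three families.

The first family consists of the functions $cu(\xi z)$, where $\xi$ runs over the roots of unity of a fixed large order. Their squares sum to a positive multiple of $\langle u^2\rangle$, and we choose $c>0$ to make the sum $-2$.

For the other two, let $N$ be a large integer, choose an integer $L>R^{2N}$, and set $q(w)=(1+w/(10L))^L=\sum q_sw^s$. Thus $q_0=1$ and $q_1=1/10$. Put $w_+=(R/z)^N$ and $w_-=(Rz)^N$. For each sign we take the family
$$(2L+1)^{-1/2}\,q(\xi w_\pm),\qquad \xi^{2L+1}=1.$$
Since $|w_\pm|\leq R^{2N}$, these functions have no zeros on $\overline A$. In each of the two families the squares sum to $1$, so altogether $\sum u_j^2=0$.

On the band $\log R-1/N\leq x\leq\log R$ we have $|w_+|\leq e$. There, a primitive of $q(\xi w_+)d\zeta$ differs from $\zeta$ by a single valued function of modulus at most $(e^{e/10}-1)/N<1/(2N)$. Lemma \ref{leaf} gives a core leaf in $A$, and the same argument applies to $w_-$. The functional $\Lambda_j$ determines the Laurent series of $1/u_j$ up to sign, and the $u_j$ are not all proportional. So we have a model.

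For stability, we use the annulus version of the computation behind \cite[Theorem C]{MS}. Set
$$\mathcal F(f)=\re\int_Af_\zeta f_{\bar\zeta}+\int_A|f_{\bar\zeta}|^2 .$$
Given $v\in H^1_0(A)$, solve $\varphi_{\bar\zeta}=\mu_v$ with $\varphi\in W^{1,2}(A)$. Write $\varphi u_j=f_j+g_j$, with $f_j$ harmonic and $g_j$ vanishing on $\partial A$. Then $\mu_vu_j=(f_j+g_j)_{\bar\zeta}$. The derivatives of $f_j$ are orthogonal to those of functions vanishing on $\partial A$, and any such function $g$ satisfies $\int|g_{\bar\zeta}|^2=\frac14\int|dg|^2$. Therefore
$$\mathcal Q(\mu_v,v)=\sum_j\int_A\frac14|d(v_j-2\re g_j)|^2-2\re\big((g_j)_\zeta(g_j)_{\bar\zeta}\big)+2|(f_j)_{\bar\zeta}|^2 .$$
As $\sum u_j^2=0$, we have $\sum(\varphi u_j)_\zeta(\varphi u_j)_{\bar\zeta}=0$, and hence $\sum\int(g_j)_\zeta(g_j)_{\bar\zeta}=-\sum\int(f_j)_\zeta(f_j)_{\bar\zeta}$. So
\begin{equation}\label{QF}
Q(v)=\frac14\sum_j\int_A|d(v_j-2\re g_j)|^2+2\sum_j\mathcal F(f_j).
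\end{equation}

After subtracting a holomorphic function from $\varphi$, we may assume that
$$\varphi=\sum_{l\leq0}a_le^{il\theta}\ \text{ on }|z|=R,\qquad \varphi=\sum_{l\geq1}a_le^{il\theta}\ \text{ on }|z|=1/R .$$
Let $\|a\|^2=\sum(1+|l|)|a_l|^2$. Below, $c$ and $C$ are positive constants that do not depend on $N$ or $v$. The first family contributes at least $-C\|a\|^2$ to $\sum\mathcal F(f_j)$. Let $f^s_\pm$ be the harmonic function with the boundary values of $\varphi w_\pm^s$. Summing over $\xi$, the other two families contribute
$$\re\int_A(f^0_\pm)_\zeta(f^0_\pm)_{\bar\zeta}+\sum_sq_s^2\int_A|(f_\pm^s)_{\bar\zeta}|^2\ \geq\ -C\|a\|^2+\frac1{100}\int_A|(f^1_\pm)_{\bar\zeta}|^2 .$$

The harmonic function $f$ equal to $e^{im\theta}$ on the inner circle and to $0$ on the outer circle has
$$\int_A|f_{\bar\zeta}|^2=\frac{\pi m}{1-R^{-4m}}\geq c\,(1+|m|)R^{4\min(m,0)},$$
with the limiting value understood at $m=0$. For $l\geq1$, the part of $\varphi w_+$ with frequency $l-N$ has coefficient $R^{2N}a_l$ on the inner circle and $0$ on the outer circle. The symmetric statement holds for $\varphi w_-$ and $l\leq0$. Different frequencies are orthogonal, so
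$$\sum_\pm\int_A|(f^1_\pm)_{\bar\zeta}|^2\geq c\sum_l\big(1+\big||l|-N\big|\big)R^{4\min(|l|,N)}|a_l|^2\geq cN\|a\|^2 .$$
For the last step use $R^{4s}\geq c(1+s)^2$ and $(1+s)(1+s')\geq1+s+s'$, for $s,s'\geq0$.

Hence $\sum\mathcal F(f_j)\geq(cN-C)\|a\|^2$. Fix $N>C/c$. If $Q(v)\leq0$, then \eqref{QF} gives $a=0$ and $v_j=2\re(\varphi u_j)$, so $v^\perp=0$.
\end{proof}

\subsection{Proof of Theorem C}
Multiplying all the $\phi_j$ by one function does not change the integrand of $Q$, but each simple zero of that function gives $\mathcal L$ monodromy $-1$. A dense row of such zeros then acts like a Dirichlet boundary condition, much as a dense row of small obstacles does \cite{RT}. We use this to cut the Jacobi operator of a closed surface into the operator of the model and a number of small stable pieces.

\begin{prop}\label{closing}
Let $p$ be a model. For every sufficiently large $g$ there are $S\in\mathbf T_g$, an annulus $A\subset S$ with non-separating core, and a non-degenerate tuple $\phi_1,\dots,\phi_k\in\QD(S)$ summing to zero, such that each $\phi_j$ has simple zeros and a core leaf in $A$.

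If $p$ is as in Proposition \ref{stable}, we can arrange in addition that $\phi$ is strictly stable, that $A$ is a copy of $A_R$ on which the $\phi_j$ have no zeros, and that as $g\to\infty$ the tuple converges locally uniformly on $A$ to a model without zeros in $A$.
\end{prop}
\begin{proof}
\emph{Step 1: general position.} Fix a large $d$, and let $\mathcal P$ be the space of $k$-tuples of Laurent polynomials with exponents in $[-d,d]$ and sum zero. Near $p$ we have the holomorphic period map
$$\Pi:\mathcal P\to\C^k,\qquad \Pi_j(p')=\oint_{\sigma_j}\sqrt{p'_j}\,d\zeta .$$
A linear relation $\sum r_jd\Pi_j=0$ at $p$ says that $r_1\Lambda_1=\dots=r_k\Lambda_k$ on polynomials with exponents in $[-d,d]$. So $\Pi$ is a submersion for large $d$. In suitable holomorphic coordinates, $\Pi^{-1}(i\R^k)$ is then an open piece of $i\R^k\times\C^{\dim\mathcal P-k}$, which lies in no proper complex analytic subset. By Lemma \ref{leaf}, we can perturb the model so that each $z^dp_j$ has $2d$ simple zeros in $\C^*$ and the $p_j$ have no common zero.

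In the situation of Proposition \ref{stable}, a small perturbation has no zeros on $\overline{A_R}$. It is also still strictly stable, since by \eqref{potential} the form $Q$ is coercive on normal sections.

In the general case, we enlarge $R$ so that the $p_j$ have no zeros on $\partial A_R$ and the model is non-degenerate on $A_R$. To see that this is possible, take non-zero Jacobi fields on several annuli $A_{R_i}$ with distinct $R_i\leq R'$, and extend them by zero to $A_{R'}$. They are linearly independent, by unique continuation, and $Q$ vanishes on their span. By \eqref{potential} their number is bounded in terms of $R'$. So only finitely many radii below $R'$ are degenerate.

The density $\omega$ of the model is in $L^{3/2}$ on the sphere. Choose radii $R=r_1<\dots<r_\ell<r_*$ such that the circles $|z|=r_i^{\pm1}$ and $|z|=r_*^{\pm1}$ avoid the zeros of the $p_j$. Let $\mathcal C$ be the union of the circles $|z|=r_i^{\pm1}$, $1\leq i\leq\ell$. We can arrange that all components of $\Omega=\hat\C\setminus(A_R\cup\mathcal C)$ have small spherical area. The H\"older and Sobolev inequalities then give
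\begin{equation}\label{small}
\int_\Omega\omega\,U^2\leq\frac1{16}\int_\Omega|dU|^2\qquad\text{for all }U\in W^{1,2}_0(\Omega).
\end{equation}

\emph{Step 2: the closed surface.} For large $g$, choose even integers $N^\pm$ with $N^++N^-=2g+2$, and integers $N_i^\pm$ with $\sum_iN_i^\pm=N^\pm-d-2$, all tending to infinity with $g$. Put
$$Z(z)=\prod_{i=1}^\ell\big(1-(z/r_i)^{N_i^+}\big)\big(1-(r_iz)^{-N_i^-}\big),\qquad
P(z)=\big(1-(z/r_*)^{N^+}\big)\big(1-(r_*z)^{-N^-}\big).$$
On $A_R$ the function $Z/P$ has a non-vanishing holomorphic square root, which tends to $1$ locally uniformly. Since $\Pi$ is a submersion, there are $p^g\to p$ in $\mathcal P$ such that the square root of
$$\phi_j=p_j^g\,\frac ZP\,\frac{dz^2}{z^2}$$
has imaginary period along $\sigma_j$. So $\phi_j$ has a core leaf in $A_R$.

Let $S$ be the compact Riemann surface $y^2=P(z)$. It is branched over the $2g+2$ zeros of $P$, and so has genus $g$. Each $\phi_j$ is regular and non-zero at $0$ and $\infty$, and has simple poles at the branch points. Its pullback to $S$ is therefore holomorphic with simple zeros. The annulus $A_R$ has two lifts, and we let $A$ be one of them. Its core does not separate $S$, because there are branch points on both sides of $A_R$.

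\emph{Step 3: the second variation.} Suppose that the conclusion fails for infinitely many $g$. Then there are normal sections $v_g$ with $Q(v_g)\leq0$, which in the general case are Jacobi fields. Since $\mathcal L$ has no parallel sections, we can normalize $\int_S|dv_g|^2=1$. Define $U_g\geq0$ on $\hat\C$ by letting $U_g^2$ be the sum of $|v_g|^2$ over the two sheets. Then $\int|dU_g|^2\leq1$.

Consider a circle $\mathcal C_0$ of $\mathcal C$. It carries $N=N_i^\pm$ equally spaced zeros of $Z$. Let $\mathcal D$ be the union of disjoint disks of radius $c/N$ centred at these zeros. On either sheet, $v_g$ changes sign on going around a zero, and antiperiodic functions satisfy $\int_0^{2\pi}|v|^2\leq4\int_0^{2\pi}|v'|^2$. Hence $\int_{\mathcal D}U_g^2\leq C/N^2$. The trace and Poincar\'e inequalities on boxes of size comparable to $1/N$ now give
$$\int_{\mathcal C_0}U_g^2\leq CN\int_{\mathcal D}U_g^2+\frac CN\int|dU_g|^2\leq\frac {C'}N .$$
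After passing to a subsequence, $U_g\to U$ weakly in $W^{1,2}$ and strongly in every $L^q$, $q<\infty$, and $U$ has zero trace on $\mathcal C$.

On the two lifts of $A_R$, the bundle $\mathcal L$ and the integrand of $Q$ are those of $p^g$. Passing to a further subsequence, the restrictions of $v_g$ converge weakly in $W^{1,2}$, on compact sets avoiding the zeros of the $p_j$, to normal sections $v',v''$ for the model. They have finite energy and $|v'|^2+|v''|^2=U^2$, so they lie in $H^1_0(A_R)$. If the $v_g$ are Jacobi fields, then so are $v'$ and $v''$.

The densities $\omega_g$ of $p^g$ converge to $\omega$ almost everywhere. They are bounded by a constant times the inverse distance to the zeros of the $p_j^g$, so they converge in $L^{3/2}$. Thus $\omega_gU_g^2\to\omega U^2$ in $L^1$. It follows that the zeroth order term in \eqref{potential} converges over the lifts of $A_R$, and that its upper limit over the rest of $S$ is at most $2\int_\Omega\omega U^2$. By lower semicontinuity and \eqref{small},
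$$0\geq\liminf Q(v_g)\geq Q(v')+Q(v'')+\frac18\int_\Omega|dU|^2 .$$
By strict stability or non-degeneracy of the model, $v'=v''=0$ and $U=0$. But then the zeroth order term tends to zero and $Q(v_g)\to1/4$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem C]
Apply Proposition \ref{closing} to the models of Propositions \ref{three} and \ref{stable}.
\end{proof}

\section{High energy minimal surfaces}\label{s:high}

Let $\phi_1,\dots,\phi_k\in\QD(S)$ be non-zero. Take a partition $\{1,\dots,M\}=I_1\sqcup\dots\sqcup I_k$ into consecutive intervals and numbers $c_a>0$, and set
\begin{equation}\label{weights}
\psi_a=c_a^2\phi_j\quad(a\in I_j),\qquad\text{where }\sum_{a\in I_j}c_a^2=1\text{ for each }j.
\end{equation}
We assume that the $\psi_a$ are distinct, and we consider one of the rays of Section \ref{s:bundles}. In this section, implied constants may depend on everything except $t$ and the twisting parameter $m$. We keep track of the constants that appear in exponents.

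\subsection{The rate of decoupling}
We need the exponent in Theorem \ref{mochizuki} to be independent of the rank. This follows by running Simpson's argument once more.

\begin{lem}\label{rate}
Let $K$ be a compact subset of an open set $\Omega\subset S$ with a conformal metric. There is $\kappa>0$, depending only on $K$, $\Omega$ and the metric, with the following property. Suppose that $\Omega\subset S^\circ$, and that on $\Omega$ an eigenvalue $\lambda$ of $\Phi$ stays at distance at least $\delta$ from all the others. Then its eigenprojection satisfies
$$t\,|\pi-\pi^*|+|D\pi|=O(e^{-\kappa\delta t})\quad\text{on }K.$$
\end{lem}
\begin{proof}
It suffices to work in the middle of a coordinate disk of radius $r$ that is relatively compact in $\Omega$, and to measure $\delta$ in the coordinate. Let $f=|\pi|^2-1=\frac12|\pi-\pi^*|^2$. We have $D_{\bar z}\pi=0$, $[\Phi,\pi]=0$, and $[D_z,D_{\bar z}]=-t^2[\Phi,\Phi^*]$. Therefore $D_{\bar z}D_z\pi=t^2[\Phi,[\Phi^*,\pi]]$, and
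$$f_{z\bar z}=|D_z\pi|^2+t^2|[\Phi,\pi^*]|^2 .$$
Let $e$ be a unit vector in the image of $\pi$. Then $\pi^*e=e+w$, with $w\perp e$ and $|w|^2=f$. The vector $(1-\pi)\pi^*e=w-|w|^2e$ has norm at least $\sqrt f$, and
$$(1-\pi)[\Phi,\pi^*]e=(\Phi-\lambda)(1-\pi)\pi^*e .$$
By Theorem \ref{mochizuki}, the eigenlines are asymptotically orthogonal. So for large $t$ we have $f\leq1$ and $|[\Phi,\pi^*]|\geq\frac\delta2\sqrt f$, whence $\Delta f\geq t^2\delta^2f$. By the maximum principle,
$$f(x+iy)\leq\frac{\cosh t\delta x+\cosh t\delta y}{\cosh(t\delta r/2)},$$
which is $O(e^{-t\delta r/4})$ on the disk of radius $r/4$.

Finally, $Y=\pi-\pi^*$ solves
$$(D_zD_{\bar z}+D_{\bar z}D_z)Y=t^2\big([\Phi,[\Phi^*,Y]]+[\Phi^*,[\Phi,Y]]\big).$$
The gradient estimate at scale $1/t$ bounds $D_z\pi=D_zY$ by $Ct\sup|Y|$. Powers of $t$ are absorbed by decreasing $\kappa$.
\end{proof}

Locally on $S^\circ$, let $\pi_{\pm a}$ be the projection for the eigenvalue $\pm\sqrt{\psi_a}$. Since $\Phi$ is complex symmetric and anticommutes with $J$, we have $\pi_a^*=\overline{\pi_a}$ and $J\pi_aJ^{-1}=\pi_{-a}$. Hence
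$$\Theta_a=\re(\pi_a-\pi_{-a})$$
is a section of $\mathfrak p$, which changes sign with $\sqrt{\psi_a}$. On compact subsets of $S^\circ$, up to exponentially small errors,
\begin{equation}\label{theta}
D\Theta_a=0,\qquad[\Phi,\Theta_a]=0,\qquad\tr(\Theta_a\Theta_b)=2\delta_{ab},\qquad\Phi=\sum_a\sqrt{\psi_a}\,\Theta_a .
\end{equation}

\subsection{Persistence}
In this subsection, the $\phi_j$ have simple zeros, sum to zero, and form a non-degenerate tuple. We say that we are in the \emph{stable case} if the tuple is strictly stable. For $\nu\in\mathcal B$ and a section $V$ of $\mathfrak p$, put
\begin{align*}
\mathcal Q_t(\nu,V)&=\int_S|D_{\bar z}V-2\nu\Phi|^2+t^2|[\Phi,V]|^2-2|\nu\Phi|^2,\\
\|(\nu,V)\|_t^2&=|\nu|_{\mathcal B}^2+\|V\|_{L^2}^2+\int_S|DV|^2+t^2|[\Phi,V]|^2,
\end{align*}
using a fixed Euclidean norm on $\mathcal B$ and a fixed conformal metric on $S$. Sagman and Smillie showed that negative directions of the limiting second variation survive at high energy \cite{SS}. Here we need to control all directions.

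\begin{lem}\label{linear}
There is $c>0$ such that, for large $t$ and all $X=(\nu,V)$,
$$\sup_{\|Y\|_t=1}|\mathcal Q_t(X,Y)|\geq c\|X\|_t .$$
In the stable case, $\mathcal Q_t(X)\geq c\|X\|_t^2$.
\end{lem}
\begin{proof}
Let $\mathcal Q_\infty$ be the form $\mathcal Q$ for the tuple $(\psi_a)$. By \eqref{weights}, its bundle is the orthogonal sum of $\mathcal L$ and further copies of the $\mathcal L_j$, and $\mathcal Q_\infty$ is the direct sum of the form for $\phi$ and of Dirichlet integrals. The $\mathcal L_j$ have no parallel sections. So by Lemma \ref{joint}, $\mathcal Q_\infty$ has trivial radical on $\mathcal B\times H^1_0$, and it is positive definite in the stable case.

Suppose that the lemma fails along a sequence $t\to\infty$, with unit vectors $X_t=(\nu_t,V_t)$. For either assertion, $\limsup\mathcal Q_t(X_t)\leq0$. Put $v_{t,a}=\frac12\tr(V_t\Theta_a)$. In an eigenbasis of $\Phi$, the off-diagonal entries of $V_t$ are controlled by $[\Phi,V_t]$. Since $V_t$ anticommutes with $J$, its diagonal entries at opposite eigenvalues are opposite. Hence $V_t-\sum v_{t,a}\Theta_a\to0$ in $L^2_{\mathrm{loc}}(S^\circ)$. By \eqref{theta}, we can pass to a subsequence so that $\nu_t\to\nu$, and $v_t\to v$ weakly in $W^{1,2}_{\mathrm{loc}}(S^\circ)$, where $v\in H^1_0$.

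Let $\nu'\in\mathcal B$, let $w$ be smooth with compact support in $S^\circ$, and set $Y_t=(\nu',\sum w_a\Theta_a)$. By \eqref{theta}, $\|Y_t\|_t$ is bounded, and
$$\mathcal Q_t(X_t,Y_t)\to2\mathcal Q_\infty\big((\nu,v),(\nu',w)\big),\qquad\liminf\mathcal Q_t(X_t)\geq2\mathcal Q_\infty(\nu,v).$$
Here the terms containing $\nu_t$ or $\nu'$ contribute arbitrarily little near $S\setminus S^\circ$, by the Cauchy-Schwarz inequality and the bound on $|\Phi|$. The remaining terms of $\mathcal Q_t(X_t)$ are non-negative. For either assertion, we conclude that $(\nu,v)=0$.

Thus $V_t\to0$ in $L^2_{\mathrm{loc}}(S^\circ)$. The Sobolev inequality bounds $|V_t|$ in $L^4(S)$, so $V_t\to0$ in $L^2(S)$. Since $\|X_t\|_t=1$, we get $\mathcal Q_t(X_t)\geq\frac14-o(1)$, a contradiction.
\end{proof}

\begin{prop}\label{persist}
Fix $\eta>0$. The following holds for all large $t$. Let $\nabla_t+b$ be a smooth compatible flat connection with $\|b\|_{L^\infty}\leq e^{-\eta t}$, whose holonomy $\rho'$ is $\rho_t$ composed with a mapping class. Then $\rho'$ has a non-degenerate minimal surface within distance $e^{-\eta t/2}$ of $S$, with energy $O(t^2)$. In the stable case it is strictly stable.
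\end{prop}
\begin{proof}
For a section $V$ of $\mathfrak p$, let $\Xi$ be the symmetric part of $e^{-V}D(e^V)+e^{-V}(\Psi+b)e^V$. The metric $\langle e^{-V}\cdot,e^{-V}\cdot\rangle$ on the flat bundle $(E,\nabla_t+b)$ defines a $\rho'$-equivariant map to the symmetric space. Up to a constant factor, its energy for the complex structure with Beltrami form $\mu\in\mathcal B$ is
$$\mathcal E_b(\mu,V)=\int_S\frac{|\Xi_{\bar z}-\mu\,\Xi_z|^2}{1-|\mu|^2}.$$
For $b=0$ we have $\Xi=\Psi+DV+\frac12[V,[V,\Psi]]$ up to third order. Since $\Phi$ is holomorphic and $\tr\Phi^2=0$, the origin is a critical point of $\mathcal E_0$, and the quadratic term there is $\mathcal Q_t(t\mu,V)$.

We regard the derivative of $\mathcal E_b$ as a map
$$\mathcal G_b:\mathcal B\times W^{1,4}\to\mathcal B^*\times W^{-1,4},$$
defined on a ball of fixed small radius. The Sobolev norms are taken with $D$, and the Sobolev embedding constants are independent of $t$ because $|d|V||\leq|DV|$. The integrand of $\mathcal E_b$ is a quadratic form in $(DV,\Psi,b)$ whose coefficients are fixed smooth functions of $(\mu,V)$. Since $W^{1,4}\subset C^0$, $L^2\subset W^{-1,4}$ and $|\Psi|=O(t)$, there is a constant $C$ such that, on this ball,
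$$\|\mathcal G_b\|_{C^2}\leq t^C,\qquad\|\mathcal G_b-\mathcal G_0\|_{C^1}\leq t^C\|b\|_{L^\infty}.$$
By Lemma \ref{linear}, the symmetric operator $d\mathcal G_0(0)$ is invertible from $\mathcal B\times W^{1,2}$ to its dual, and the inverse is bounded by a power of $t$. Its principal part is a multiple of $D^*D$. The $L^4$ elliptic estimate at scale $1/t$ therefore gives $\|d\mathcal G_0(0)^{-1}\|\leq t^C$ in the spaces above, after increasing $C$.

As $b$ is exponentially small, the contraction mapping principle gives a zero $(\mu,V)$ of $\mathcal G_b$ with norm at most $t^{C'}e^{-\eta t}$. The corresponding map is continuous and weakly harmonic, so it is the harmonic map for the complex structure $\mu$. Since $\mathcal B$ is a chart for $\mathbf T_g$ near $S$, the equation $\partial_\mu\mathcal E_b=0$ says that this complex structure is a critical point of $\mathbf E_{\rho'}$. Its energy is $\mathbf E_{\rho_t}(S)+o(1)=O(t^2)$.

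As bilinear forms on $\mathcal B\times W^{1,2}$, the Hessians of $\mathcal E_b$ at $(\mu,V)$ and of $\mathcal E_0$ at the origin differ by an exponentially small amount. So the former is non-degenerate, and positive definite in the stable case. The Hessian of $\mathbf E_{\rho'}$ is its Schur complement with respect to the $V$ block, which is the invertible Jacobi operator of the harmonic map. It inherits both properties.
\end{proof}

\subsection{Twisting the flat connection}
For a single differential with a closed leaf, the hyperbolic length of the leaf's homotopy class is exponentially small along the ray, so Dehn twists change the hyperbolic metric very little. The next proposition is the corresponding statement in higher rank. It does not require $\sum\phi_j=0$.

\begin{prop}\label{twist}
Suppose that $\phi_1,\dots,\phi_k$ have core leaves and no zeros in an annulus $A\subset S$, and let $\tau$ be the Dehn twist about its core. For every sufficiently large $M$, one can choose the data \eqref{weights} so that the following holds for each of the rays. There is $\eta>0$ such that, for all large $t$ and all $|m|\leq e^{\eta t}$, the representation $\rho_t\circ\tau^{2m}$ is the holonomy of a compatible flat connection $\nabla_t+b$ with $\|b\|_{L^\infty}=O(e^{-\eta t})$.

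If $k=1$, one can take $M=1$. In general, the lower bound on $M$ depends only on the restrictions $\phi_j|_A$, and is uniform under small perturbations of them that keep the periods imaginary.
\end{prop}
\begin{proof}
Fix a conformal metric on $A$, and compact annuli $A_0\subset\operatorname{int}A_1$, $A_1\subset A$, such that the interior of $A_0$ contains the support of a leafwise twist $\tau_j$ for each $\phi_j$. Identify $A_0$ with $[0,1]\times S^1$. The function $h_j=2\re\int\sqrt{\phi_j}$ is single valued on $A$, and $h_j\circ\tau_j=h_j$. Let $\kappa$ be the constant of Lemma \ref{rate} for $A_0\subset\operatorname{int}A_1$. Below, $C_0$ and $C_1$ are large constants that depend only on these choices and on $\sup_{A_1}|\phi_j|$. They do not depend on $M$ or the $c_a$, and they can be chosen uniformly under small perturbations.

\emph{Step 1: the scales.} Write $s_j=|I_j|^{-1/2}$ and $s_{k+1}=0$. For $a\in I_j$ we choose distinct $c_a\in[s_j/2,2s_j]$ satisfying \eqref{weights}. We pick the sizes $|I_j|$ inductively, starting with any $|I_1|$. Suppose that the first $j$ blocks are chosen. Let $2\delta_j>0$ be a strict lower bound, over $A_1$, for the distances between $0$ and the eigenvalues $\pm\sqrt{\psi_a}$ in these blocks, and between any two of these eigenvalues. We can take $\delta_j\leq\delta_{j-1}$. If $j<k$, choose $|I_{j+1}|>|I_j|$ so large that
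\begin{equation}\label{scales}
2s_{j+1}\sup_{A_1}|\phi_{j+1}|^{1/2}<\delta_j,\qquad 4C_1s_{j+1}<\kappa\delta_j .
\end{equation}
The last block can have any sufficiently large size, so every large $M$ occurs. The inequalities are strict, which gives the asserted uniformity. On $A_1$, each eigenvalue in the $j$-th block is at distance at least $\delta_j$ from all the others. Put $\epsilon_j=e^{-\kappa\delta_jt}$, so that $\epsilon_1\leq\dots\leq\epsilon_k$.

\emph{Step 2: an orthogonal splitting.} We construct mutually orthogonal real line subbundles $\ell_{\pm a}\subset E|_{A_0}$, with $\ell_{-a}=J\ell_a$, whose orthogonal projections satisfy
$$t\,|P_{\pm a}-\pi_{\pm a}|+|DP_{\pm a}|=O(\epsilon_j),\qquad a\in I_j.$$
Suppose that the earlier lines have been found, and compress $\Theta_a$ to their orthogonal complement. By Lemma \ref{rate}, the result is a section of $\mathfrak p$ that differs from $\pi_a-\pi_{-a}$ by $O(\epsilon_j/t)$ and has derivative $O(\epsilon_j)$. We take its eigenlines for the simple eigenvalues near $\pm1$.

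Let $E_j$ be the sum of the $\ell_{\pm a}$ with $a\in I_j$, and let $F_j$ be the orthogonal complement of $E_1\oplus\dots\oplus E_{j-1}$. Thus $F_1=E$, $F_j=E_j\oplus F_{j+1}$, and $F_{k+1}$ has rank at most $1$. All of these bundles are $J$-invariant. Give $E_j$ the compatible flat connection $\nabla^{E_j}$ equal to $d\pm tc_a\,dh_j$ on $\ell_{\pm a}$, where $d$ is the metric connection of the line bundle. Let $\widetilde\nabla^j$ be the compression of $\nabla_t$ to $F_j$. Since $\Psi$ is symmetric and $\Psi P_{\pm a}=\pm tc_a\,dh_j\,P_{\pm a}+O(\epsilon_j)$, we have
$$\widetilde\nabla^j=\nabla^{E_j}\oplus\widetilde\nabla^{j+1}+O(\epsilon_j).$$
The symmetric part of $\widetilde\nabla^j$ has operator norm at most $C_0s_jt+o(1)$. So along a path of a given bounded length $L$, parallel transport for $\widetilde\nabla^j$ has norm $O(e^{C_0Ls_jt})$. The same is true for every connection at bounded distance from $\widetilde\nabla^j$.

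The connections $\widetilde\nabla^j$ need not be flat, but we can correct them. Since $\nabla_t$ is flat, the curvature of $\widetilde\nabla^{j+1}$ is quadratic in the off-diagonal blocks, and so is $O(\epsilon_j^2)$. In the coordinates $(r,\theta)\in[0,1]\times S^1$, solve
$$\widetilde\nabla^{j+1}_r\beta=-[\widetilde\nabla^{j+1}_r,\widetilde\nabla^{j+1}_\theta],\qquad\beta|_{r=0}=0 .$$
Then $\nabla^{j+1}=\widetilde\nabla^{j+1}+\beta\,d\theta$ is flat and compatible, and $\beta=O(e^{C_1s_{j+1}t}\epsilon_j^2)=O(\epsilon_j)$ by \eqref{scales}. With $\nabla^1=\nabla_t$, we now have flat connections satisfying
\begin{equation}\label{tower}
\nabla^j=\nabla^{E_j}\oplus\nabla^{j+1}+O(\epsilon_j).
\end{equation}

\emph{Step 3: twisting one scale at a time.} An \emph{$m$-twist} of a compatible flat connection $\nabla$ over $A_0$ is a connection $T^*\nabla$, where $T$ is a compatible bundle automorphism that is the identity near $\partial A_0$ and covers a representative of $\tau^{2m}$. We are free to change this representative without changing $T^*\nabla$, by composing $T$ with parallel transport along an isotopy.

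Let $\eta=\kappa\delta_k/4$. We prove by downward induction on $j$ that, for all $|m|\leq e^{\eta t}$, the connection $\nabla^j$ has an $m$-twist at distance $O(e^{-\eta t})$ from $\nabla^j$.

A real Euclidean line bundle has monodromy $\pm1$, so an even power of a twist lifts to an isometry that is the identity near $\partial A_0$. Hence $\nabla^{k+1}$ is an $m$-twist of itself, which starts the induction. In the same way, $\tau_j^{2m}$ lifts to a compatible isometry $T'$ of $E_j$ preserving each line. Since $h_j\circ\tau_j=h_j$, we have $T'^*\nabla^{E_j}=\nabla^{E_j}$.

Assume the claim for $j+1$, and write the given $m$-twist as $T^*\nabla^{j+1}$, with $T$ covering $\tau_j^{2m}$. We show that
\begin{equation}\label{Tbound}
|T^{\pm1}|=O(e^{C_1s_{j+1}t}),
\end{equation}
uniformly in $m$. Let $H$ be the holonomy of $\nabla^{j+1}$ around $A_0$, based on $\partial A_0$. Along an arc $[0,1]\times\{\theta\}$, the parallel transports of $\nabla^{j+1}$ and of an $m'$-twist differ by $H^{\pm2m'}$. By the inductive hypothesis, both transports obey the bound from Step 2 whenever $|m'|\leq e^{\eta t}$. So all these powers $H^{2m'}$ are $O(e^{2C_0Ls_{j+1}t})$, where $L$ is the length of the arc.

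Now join $\partial A_0$ to a point $y$ by a radial arc $\sigma$. Then $T_y$ is the inverse of the $T^*\nabla^{j+1}$-transport along $\sigma$, followed by the $\nabla^{j+1}$-transport along $\tau_j^{2m}\sigma$. The latter path is homotopic, with fixed endpoints, to $2m'$ turns around $A_0$ for some $|m'|\leq|m|$, preceded and followed by paths of bounded length. Since $\nabla^{j+1}$ is flat, this proves \eqref{Tbound}.

Pull back \eqref{tower} by $T'\oplus T$. Using \eqref{Tbound} and $|d\tau_j^{2m}|=O(1+|m|)$, we get
$$(T'\oplus T)^*\nabla^j=\nabla^{E_j}\oplus T^*\nabla^{j+1}+O\big((1+|m|)\,e^{2C_1s_{j+1}t}\,\epsilon_j\big).$$
By \eqref{scales}, the error is $O(e^{(\eta-\kappa\delta_j/2)t})=O(e^{-\eta t})$. Comparing with \eqref{tower} completes the induction.

Finally, an $m$-twist of $\nabla^1=\nabla_t$ extends by $\nabla_t$ to a flat connection on $S$, whose holonomy is $\rho_t\circ\tau^{2m}$.
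\end{proof}

\subsection{Proofs of Theorems A and B}

\begin{proof}[Proof of Theorem A]
For $g\geq g_0$, take $S$, $A$ and the strictly stable tuple $\phi$ from Propositions \ref{stable} and \ref{closing}. Proposition \ref{twist} applies for all $M\geq M_0$. After increasing $g_0$, we can take $M_0$ independent of $g$, because the $\phi_j|_A$ converge. Given $n\geq n_0=2M_0$, let $M=\lfloor n/2\rfloor$, and let $\rho_t$ be the holonomy of the Hitchin ray for the data given by Proposition \ref{twist}.

By Propositions \ref{twist} and \ref{persist}, there is $\eta>0$ such that, for large $t$ and $|m|\leq e^{\eta t}$, the representation $\rho_t\circ\tau^{2m}$ has a strictly stable minimal surface within distance $e^{-\eta t}$ of $S$. Its energy functional is the translate of $\mathbf E_{\rho_t}$ by $\tau^{\pm2m}$, with the sign fixed by the convention for the action, and $\tau$ is an isometry of $\mathbf T_g$. So $\rho_t$ has the required minimal surfaces.

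The standard inclusions of $\mathrm{Sp}(2M,\R)$ and $\mathrm{SO}(M,M+1)$ in $\mathrm{SL}(n,\R)$ take Hitchin representations to Hitchin representations \cite{Hi}. They induce totally geodesic embeddings of symmetric spaces, so they change the energy functional only by a constant factor.
\end{proof}

\begin{proof}[Proof of Corollary A]
The proof of Theorem A covers the types $A$, $B$ and $C$ in large rank. For type $D$, use the inclusion $\mathrm{SO}(M,M+1)\subset\mathrm{SO}(M+1,M+1)$, which preserves the principal $\mathrm{SL}(2,\R)$. Only finitely many groups remain. Since $\tau$ has infinite order and the mapping class group acts properly on $\mathbf T_g$, the distance from $\tau^{2m}S$ to $\tau^{2m'}S$ tends to infinity with $|m-m'|$. Choose $N$ widely spaced integers $m$, and then take $t$ large.
\end{proof}

\begin{proof}[Proof of Theorem B]
Increasing $g_0$ if necessary, take the triple from Theorem C, or the strictly stable $k$-tuple if $n\geq k$. Note that $n_0\geq k$. Choose data \eqref{weights} with $M=n$, and let $\rho_t$ be the holonomy of the product ray. The $\psi_a$ can be taken distinct: the perturbation in Step 1 of Proposition \ref{closing} can be chosen so that no two $\phi_j$ are proportional, and we use distinct $c_a$ within each block.

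Apply Proposition \ref{twist}, with $k=M=1$, to each rank $2$ summand, in a band of closed leaves of its own differential. All these bands have core homotopic to $\gamma$. So, for some $\eta>0$ and all $|m|\leq e^{\eta t}$, the direct sum of the resulting connections is at distance $O(e^{-\eta t})$ from $\nabla_t$ and has holonomy $\rho_t\circ\tau^{2m}$, up to conjugation. We conclude with Proposition \ref{persist}, as in the proof of Theorem A.
\end{proof}

\end{document}
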